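\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Al}{\mathfrak{A}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The largest finite subgroups of $\Cr_3(\Q)$]{The largest finite subgroups of the space Cremona group over the rationals}
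\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal order of a finite subgroup of the Cremona group of rank~$3$ over $\Q$ is $10\,368$. The same upper bound holds for every geometrically rationally connected threefold over $\Q$ with a smooth real point. The best bound known before was greater than $10^{16}$.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper is about the Cremona group $\Cr_3(\Q)$, that is, the automorphism group of the field $\Q(x,y,z)$. We begin with an example. The substitutions
$$
x\mapsto \frac1x \qquad\text{and}\qquad x\mapsto\frac{2x-1}{x+1}
$$
generate a dihedral group $\mathfrak D_6\subset\PGL_2(\Q)$ of order $12$. Hence the group
\begin{equation}\label{eq:ex}
(\mathfrak D_6\times\mathfrak D_6\times\mathfrak D_6)\rtimes\Sy_3
\end{equation}
of order $10\,368$ acts faithfully on $\PP^1\times\PP^1\times\PP^1$ over $\Q$.

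Minkowski bounded the orders of finite subgroups of $\GL_n(\Q)$. Serre~\cite{Ser} did the same for $\Cr_2(\Q)$ and asked for such bounds in higher rank. Prokhorov and Shramov~\cite{PS1} showed that bounds exist, but their argument gives no explicit values. In rank~$2$ the exact answer is known.

\begin{theorem}[{\cite{Abo}, Theorem 1.1}]\label{t1}
The maximal order of a finite subgroup of $\Cr_2(\Q)$ is $432$.
\end{theorem}

In rank $3$ an explicit bound was found recently by Zaitsev.

\begin{theorem}[{\cite{Zai}}]\label{t2}
The order of a finite subgroup of $\Cr_3(\Q)$ is at most $24\,103\,053\,950\,976\,000$.
\end{theorem}

Zaitsev's bound applies more generally to rationally connected threefolds with a rational point. He points out that \eqref{eq:ex} is the largest example known to him. Our main result is that there is no larger one.

\begin{theorem}\label{t3}
Let $X$ be a geometrically rationally connected threefold over $\Q$ which has a smooth real point. Then every finite subgroup $G\subset\Bir(X)$ satisfies
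$$
|G|\le 10\,368 .
$$
\end{theorem}

\begin{corollary}\label{c1}
The maximal order of a finite subgroup of $\Cr_3(\Q)$ is $10\,368$.
\end{corollary}

The assumption on real points cannot be dropped: the cube of the conic $x^2+y^2+z^2=0$ carries an action of $\Sy_4^3\rtimes\Sy_3$, which has order $82\,944$. We do not classify the groups that attain the bound. Table~\ref{tab1} collects the answers in ranks up to~$3$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
Group & Maximal order & A subgroup of this order & Variety\\
\hline
$\Cr_1(\Q)$ & $12$ & $\mathfrak D_6$ & $\PP^1$\\
$\Cr_2(\Q)$ & $432$ & $(\Z/6\Z)^2\rtimes\mathfrak D_6$ & a sextic del Pezzo surface\\
$\Cr_3(\Q)$ & $10\,368$ & $\mathfrak D_6^3\rtimes\Sy_3$ & $\PP^1\times\PP^1\times\PP^1$\\
\hline
\end{tabular}
\medskip
\caption{The largest finite subgroups of Cremona groups over $\Q$.}\label{tab1}
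\end{table}

As in \cite{PS2} and \cite{Zai}, we reduce to Fano threefolds and study stabilizers of special points. We constantly use the fact that the Galois group commutes with $G$, which is also the main tool for cubic surfaces in~\cite{Vik}. Actions of finite groups on dual complexes were used in~\cite{Mor}, \cite{EJM} and~\cite{Log}, and real points were used to restrict simple groups in~\cite{CPP}. In our argument real points ensure that an invariant sum of squares of anticanonical sections is nonzero. Either the corresponding pair is not klt, and then $G$ is bounded through a dual complex, or this section imposes strong conditions on all stabilizers.

The paper is organized as follows. In \S\,\ref{s2} we collect facts about linear groups. In \S\,\ref{s3} we treat surfaces and fibrations. In \S\,\ref{s4} we reduce to exceptional Fano threefolds. The non-Gorenstein ones are studied in \S\,\ref{s5}, and the Gorenstein ones in \S\,\ref{s6} and \S\,\ref{s7}. In \S\,\ref{s8} we prove Theorem~\ref{t3} and Corollary~\ref{c1}.

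\subsection*{Notation}
We fix $\overline\Q\subset\C$. We write $\zeta_n$ for a primitive $n$th root of unity, $\mu_n$ for the group it generates, and $\varphi$ for Euler's function. The number of roots of unity in a number field $L$ is $e=e(L)$. The groups $\Al_4$, $\Sy_4$ and $\Al_5$ are called \emph{polyhedral}. A variety is \emph{real} if its function field is formally real. Over $\Q$ this means that it has a smooth real point, and then real points are Zariski dense.

If a finite group $G$ acts on a variety $X$ over $\Q$, then $\Gamma=G\times\mathrm{Gal}(\overline\Q/\Q)$ acts on $X_{\overline\Q}$. Whenever a point or a subvariety of $X_{\overline\Q}$ is under discussion, $N$ is the length of its $\Gamma$-orbit, $H$ is its stabilizer in $G$, $L$ is its field of definition, and $m=[L:\Q]$. Thus
$$
|G|\le N|H|\qquad\text{and}\qquad m\mid N .
$$

\section{Preliminaries}\label{s2}

The characters of an abelian group $A$ are written additively and form the group $\widehat A$. Those occurring in a representation are its \emph{weights}. A representation defined over $\Q$ contains all Galois conjugates of each of its complex constituents, with equal multiplicities. A weight of order $n$ has $\varphi(n)$ conjugates, and they all generate the same subgroup. We use the following values without further comment:
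$$
\begin{array}{c|cccccccc}
\varphi(n)\le & 2&4&6&10&14&18&30&45\\ \hline
n\le & 6&12&18&30&42&60&90&150
\end{array}
$$
The maximal orders of finite subgroups of $\GL_n(\Q)$ for $n=1,\dots,5$ are
\begin{equation}\label{eq:GL}
2,\quad 12,\quad 48,\quad 1152,\quad 3840,
\end{equation}
see, for instance, \cite{BDEPS}.

Let $k$ be a field of characteristic zero in which the algebraic closure of $\Q$ is a number field $L$. A finite group of automorphisms of a smooth conic over $k$ is cyclic, dihedral or polyhedral. If it contains an element of order $n$, then $\zeta_n+\zeta_n^{-1}\in L$. We denote by $c=c(L)$ the largest order allowed by these conditions. Then:
\begin{itemize}
\item $c=24$ if $L$ is $\Q$ or imaginary quadratic;
\item $c\le60$ if $[L:\Q]\le5$ or $[L:\Q]=7$;
\item $c\le180$ if $[L:\Q]\le15$, and $c\le124$ if in addition the degree is odd.
\end{itemize}
Polyhedral groups do not act faithfully on real conics, so for a real conic with $L=\Q$ the bound is $12$.

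\begin{lemma}\label{l:GL3}
Let $[L:\Q]\le15$, and let $H\subset\GL_3(L)$ be finite. Then $|H|\le450$ or one of the following holds.
\begin{enumerate}
\item[(i)] $H\subset\GL_2(L)\times\GL_1(L)$. In this case the intersection $Z\subset\mu_e^2$ of $H$ with the centre of this product has index at most $c$.
\item[(ii)] $H$ has a diagonal subgroup $A\subset\mu_e^3$ of index at most $6$.
\item[(iii)] The image of $H$ in $\PGL_3(\C)$ is $\Al_5$, $\Al_6$, $\mathrm{PSL}_2(\mathbb F_7)$, or a subgroup of order $36$, $72$ or $216$ of the Hessian group. Accordingly, $L$ contains $\sqrt5$, $\sqrt5$, $\sqrt{-7}$ or $\zeta_3$.
\end{enumerate}
In particular, $|H|\le2160$ if $[L:\Q]\le2$. If $[L:\Q]$ is odd, then $|H|\le248$.
\end{lemma}

\begin{proof}
Primitive groups are listed in~\cite{Bli} and give~(iii). Groups reducible over $L$ give~(i). Otherwise $H$ has a normal diagonal subgroup $A$ with three distinct weights, and $H/A\subset\Sy_3$. The Galois group of $L$ permutes the weights and commutes with $H/A$, and together they act transitively. If the Galois action is trivial, we get~(ii). If not, then it is transitive and $[H:A]\le3$. So $A$ is cyclic, $\varphi(|A|)\le45$, and $|H|\le450$.

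A field of odd degree embeds in $\R$. In this case $H\subset\{\pm1\}\times\SO(3)$ and $|H|\le2c$.
\end{proof}

\section{Surfaces and fibrations}\label{s3}

For varieties over $\Q$ with a rational point, assertion~(i) below and the case of fibrations are treated in~\cite{Abo} and~\cite{Zai}. We need somewhat more general statements.

\begin{lemma}\label{l:surf}
Let $k$ be a field of characteristic zero in which the algebraic closure $L$ of $\Q$ has degree at most $2$. Let $S$ be a geometrically rational surface over $k$, and let $G\subset\Bir(S)$ be finite.
\begin{enumerate}
\item[(i)] If $L=\Q$ and $S$ is real, then $|G|\le432$.
\item[(ii)] If $L$ is $\Q$ or imaginary, then $|G|\le648$ or $G\simeq\Sy_4^2\rtimes\Z/2\Z$.
\item[(iii)] If $G$ is solvable, then $|G|\le1728$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S$ is a $G$-conic bundle or a $G$-minimal del Pezzo surface. For a conic bundle, $|G|\le12^2$ in case~(i), and $|G|\le24^2$ otherwise.

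Suppose that $K_S^2\le5$. Then $|G|\le336$ unless $S$ is a cubic, in which case $|G|\le648$ (see~\cite{DI}). For a cubic over a field without $\zeta_3$ one has $|G|\le120$ by \cite{Vik}, Theorem~3.

Let $S$ be a form of $\PP^1\times\PP^1$. If the rulings are defined over $k$, then a subgroup of index at most $2$ acts on a product of two conics factor by factor, and the assertions follow. Otherwise such a subgroup acts faithfully on one conic over a quadratic extension of $k$, so $|G|\le120$.

Let $K_S^2=6$, and let $A$ be the intersection of $G$ with the torus $\Aut^0(S)$. Then $\widehat A$ is a quotient of the hexagonal lattice on which the Galois group acts by scalars. The image $\Sigma\subset\mathfrak D_6$ of the Galois group commutes with $G/A$. If $\Sigma\subset\{\pm1\}$, then the exponent $n$ of $A$ satisfies $\zeta_n+\zeta_n^{-1}\in L$, and $|G|\le12n^2$, as required. Otherwise the lattice has a basis $u,\sigma u$ with $\sigma\in\Sigma$. So $A$ is cyclic, $\varphi(|A|)\le12$, and $|G|\le6\cdot42$.

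Finally, let $K_S^2=9$ and $|G|>360$. Then $G$ is not primitive~\cite{Bli}. It has a unique isolated fixed point or a unique invariant triangle of points. Blowing up, we return to a conic bundle or to degree~$6$.
\end{proof}

By a \emph{$G$-fibration} of a threefold we mean a $G$-equivariant dominant rational map over $\Q$ onto a curve or a surface, with geometrically rational generic fibre.

\begin{corollary}\label{c:fib}
If $X$ and $G$ are as in Theorem~\ref{t3} and $X$ has a $G$-fibration, then $|G|\le12\cdot432=5184$.
\end{corollary}

\begin{proof}
Both the base and the generic fibre are real and geometrically rational.
\end{proof}

\section{Exceptional Fano threefolds}\label{s4}

From here to the end of \S\,\ref{s7}, $X$ is a real Fano threefold over $\Q$ with terminal singularities, and $G\subset\Aut(X)$ is a finite group such that $\mathrm{Cl}(X_{\overline\Q})^\Gamma$ has rank~$1$. Put
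$$
R_k=H^0(X,-kK_X),\qquad V=R_1,\qquad h=\dim V .
$$
These spaces are representations of $G$ over $\Q$. The next definition is a version of Shokurov's notion of exceptionality.

\begin{definition}\label{d1}
We call $X$ \emph{exceptional} if for every nonzero $G$-invariant $\Q$-subspace $W\subset R_k$, $k>0$, and every divisorial valuation $v$ of $\C(X)$ we have
$$
\min_{s\in W}v(s)<k\,a_X(v),
$$
where $a_X(v)$ is the log discrepancy.
\end{definition}

\begin{proposition}\label{p:nonexc}
If $X$ is not exceptional, then $|G|\le10\,368$.
\end{proposition}

\begin{proof}
\emph{Step 1: the dual complex.} Choose $W\subset R_k$ violating the definition, and let $\lambda\le1$ be the log canonical threshold of $\frac1k|W|$. Let $\Delta$ be $\lambda/k$ times the average of many general members of $|W|$, plus a general effective $\Q$-divisor equivalent to $-(1-\lambda)K_X$. Then $K_X+\Delta\sim_\Q0$, and $(X,\Delta)$ is log canonical but not klt. Its log canonical places depend only on $W$, so $\Gamma$ permutes them.

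Take an equivariant log resolution, and let $\mathcal D$ be the dual complex of the divisors of log discrepancy zero. After blowing up strata, $\mathcal D$ is simplicial and no element of $\Gamma$ takes a vertex to an adjacent one. By \cite{KX} (see in particular Paragraph~33), $\mathcal D$ is homeomorphic to the dual complex of any crepant dlt model. It is a point, two points, an interval, a circle, a disc, $S^2$ or $\R\PP^2$.

Take an equivariant dlt modification $(Y,\Delta_Y)$ and run a $G$-minimal model program for $K_Y+\Delta_Y-\varepsilon\lfloor\Delta_Y\rfloor$ (see~\cite{P3}). It ends with a Mori fibre space $Y'$. By Corollary~\ref{c:fib} we may assume that the base is a point. Then the non-klt locus of $(Y',\Delta_{Y'})$ is an ample reduced divisor $E'$. Let $F$ be the reduced part of the boundary on a dlt modification of this pair. Relative and global Kawamata--Viehweg vanishing give
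$$
H^i(\OO(-F))=H^i(Y',\OO(-E'))=0\quad\text{for } i\le2 .
$$
So $F$ is connected and $H^1(F,\OO_F)=0$. Since $H^1(\mathcal D,\C)$ embeds in $H^1(F,\OO_F)$ (see~\cite{KX}), the complex $\mathcal D$ is neither two points nor a circle.

\emph{Step 2: short orbits.} Let $E$ be a vertex of $\mathcal D$. The subgroup of $G$ fixing $E$ pointwise acts faithfully in the normal direction, so its order is at most $e(L)$.

Suppose that $\Gamma$ fixes $E$. By adjunction $E$ is birational to a log Calabi--Yau surface. If $\dim\mathcal D>0$, then $E$ is rational or ruled over a curve of genus~$1$. If $\mathcal D$ is a point, then $E$ has irregularity zero by Step~1, so it is birationally rational, K3 or Enriques. A finite group acting on a rational $E$ has order at most $1152$ by Lemma~\ref{l:surf}. In the ruled case the order is at most $24\cdot2\cdot16$, since an elliptic curve over $\Q$ has at most $16$ rational torsion points~\cite{Maz}. In the K3 and Enriques cases it is at most $3840$ by~\cite{Kon}. Thus $|G|\le7680$.

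It remains to consider $\mathcal D=S^2$ or $\R\PP^2$. The action of $\Gamma$ is conjugate to that of a finite subgroup of $\mathrm O(3)$, or of $\SO(3)$ for $\R\PP^2$. Suppose that its image in $\mathrm O(3)/\{\pm1\}$ is cyclic or dihedral. Then some vertex $E$ has $N\le2$. The surface $E$ is rational, since it contains a zero-dimensional log canonical centre. The group $H$ acts on the link of $E$, which is a circle. The kernel of this action fixes a triple point and the three divisors through it, so it is abelian. Thus $H$ has derived length at most $3$, while $\Sy_4^2\rtimes\Z/2\Z$ has derived length~$4$. Lemma~\ref{l:surf} gives $|G|\le2\max\{6\cdot648,\,2\cdot1728\}=7776$.

\emph{Step 3: polyhedral actions.} Now the image of $\Gamma$ modulo $\pm1$ is polyhedral. The images $\overline G$ of $G$ and $\Sigma$ of the Galois group commute, so one of them lies in $\{\pm1\}$. Let $A$ be the kernel of $G\to\overline G$, and let $L_0/\Q$ be the extension with group $\Sigma$. The triple points and the divisors through them are defined over $L_0$. Hence $A\subset\mu_e^3$, where $e=e(L_0)$.

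Suppose that $\overline G\subset\{\pm1\}$. The abelianization of $\Sigma$ has order at most $6$, so $e\le18$. If $e\ne18$, then $|G|\le2\cdot14^3$. If $e=18$, then an element of order $3$ of $\Sigma$ fixes a vertex $E$ and moves $\zeta_9$. At most $6$ elements of $A$ fix $E$ pointwise, so $|G|\le2\cdot6\cdot18^2$.

Suppose that $\Sigma\subset\{\pm1\}$. Then $e\le6$. Unless $\overline G$ contains $\Al_5$, we get
$$
|G|\le6^3\cdot48=10\,368 .
$$
If $\overline G\supset\Al_5$, it suffices to show that $|A|\le72$. If this fails, then $L_0=\Q(\zeta_3)$ and $A\supset\mu_3^3$. The preimage of $\Al_5$ centralizes $\mu_3^3$, because $5\nmid|\GL_3(\mathbb F_3)|$. Let $E$ be a vertex on an axis of order~$5$, and let $a\in\mu_3^3$ fix $E$ pointwise with normal eigenvalue $\zeta_3$. The antipodal vertex is the image of $E$ under an element of $\Al_5$, so the normal eigenvalue of $a$ there is $\zeta_3$. It is also the Galois conjugate of $E$, so this eigenvalue is $\zeta_3^{-1}$. This is a contradiction.
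\end{proof}

For the rest of \S\S\,\ref{s4}--\ref{s7} we assume that $X$ is exceptional. In particular, $V$ contains no $G$-invariant line defined over $\Q$. The next two lemmas use real points.

\begin{lemma}\label{l:square}
If $R_k\ne0$, then $R_{2k}$ contains a nonzero $G$-invariant section $\Phi$. The pair $(X,\frac1{2k}\operatorname{div}\Phi)$ is klt.
\end{lemma}

\begin{proof}
An invariant positive definite quadratic form on the dual of $R_k$ gives an invariant section $\Phi=\sum c_is_i^2$ with $c_i>0$. It is nonzero because $\Q(X)$ is formally real. Now apply Definition~\ref{d1} to $\Q\Phi$.
\end{proof}

\begin{lemma}\label{l:conj}
One cannot write $-K_X=\sum_i(M_i+\overline M_i)$, where the $M_i$ are effective classes in $\mathrm{Pic}(X_\C)$, the bar is complex conjugation, and $G$ permutes the pairs $\{M_i,\overline M_i\}$.
\end{lemma}

\begin{proof}
Suppose that one can. The real sections $\prod s_i\overline s_i$ with $s_i\in H^0(M_i)$ span a convex cone in $V\otimes\R$. Evaluation at real points shows that a sum of nonzero elements of this cone is nonzero. Each element of $G$ maps the cone to itself or to its negative. Averaging with signs gives a nonzero eigenvector for a character $G\to\{\pm1\}$. This eigenspace is defined over $\Q$, so $V$ contains an invariant line, which is impossible.
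\end{proof}

\section{Non-Gorenstein threefolds}\label{s5}

In this section $X$ is not Gorenstein. Let $\{(b,r)\}$ be its basket~\cite{Reid}. Since $-K_X\cdot c_2(X)>0$ by~\cite{IJL}, the Riemann--Roch formulas of~\cite{Reid} give
\begin{equation}\label{eq:RR}
\sum\Bigl(r-\frac1r\Bigr)<24,\qquad (-K_X)^3=2h-6+\sum\frac{b(r-b)}r .
\end{equation}

We first fix notation for a germ $(\C^3,0)/\{\pm1\}$ with an action of a finite group $H$. Lift the action to a linear one on $\C^3$. Sections of $-kK$ have the form $f\cdot(dx\wedge dy\wedge dz)^{-k}$, where $f$ has the parity of $k$. For $k=1$ the linear functions $f$ give a faithful three-dimensional representation $U$ of $H$. Let $A\subset H$ be diagonal, with weights $\chi_1,\chi_2,\chi_3$ on $U$. The section given by the monomial $x^{a_1}y^{a_2}z^{a_3}$ of degree $k+2j$ has weight
\begin{equation}\label{eq:wt}
(a_1-j)\chi_1+(a_2-j)\chi_2+(a_3-j)\chi_3 .
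\end{equation}
If $\frac1k\operatorname{div}f$ is klt, then the point $(k,k,k)$ is interior to the Newton polyhedron of $f$. In particular, $\operatorname{mult}f<3k$ and $z^k\nmid f$.

\begin{lemma}\label{l:point}
Let $P$ be a non-Gorenstein point. If it has type $\frac12(1,1,1)$, then $H\subset\GL_3(L)$. If it has any other type, then $|H|\le e^3c$. For type $\frac13(1,1,2)$ we have $H\subset\GL_2(L)\times\GL_1(L)$.
\end{lemma}

\begin{proof}
Let $r$ be the index of $P$. The lifts of $H$ to the index one cover form a central extension of $H$ by $\mu_r$. Let $\theta$ be its character on a generator of the canonical sheaf. For $0\le i<r$ let $T_i$ be the part of the cotangent space on which $\mu_r$ acts by $\theta^i$, and give it degree $i$. Then $T_i\otimes\theta^{-i}$ is a representation of $H$. It is defined over $L$, being a graded piece of the conormal module of the reduced fibre of $\operatorname{Spec}\bigoplus_{i\in\Z}\OO(iK_X)$ over $P$.

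We use Mori's classification (see \cite{Reid}, \S\,6). Either the cover is smooth with coordinates of degrees $1$, $a$, $r-a$, or it is a hypersurface whose equation contains two monomials with degrees differing by $r$. In both cases an element acting on every $T_i$ by $\theta^i$ satisfies $\theta^r=1$, so it lies in $\mu_r$. Thus $H$ embeds in $\prod\GL(T_i\otimes\theta^{-i})$. Apart from type $\frac12(1,1,1)$, there are two possibilities. Either the dimensions of the nonzero $T_i$ are $(2,1,1)$, $(2,1)$ or all equal to $1$, or they are $(3,1)$ and the equation has a nonzero quadratic part on the three-dimensional summand. In the last case $H$ preserves a smooth conic or a line over $L$. The bound follows.
\end{proof}

\begin{lemma}\label{l:h0}
If $h=0$, then $|G|\le10\,368$.
\end{lemma}

\begin{proof}
Consider an orbit of non-Gorenstein points. By \eqref{eq:RR} we have $N\le15$, and $N\le8$ unless the type is $\frac12(1,1,1)$. If $N$ is odd, then Lemmas~\ref{l:GL3} and~\ref{l:point} give $|G|\le\max\{15\cdot248,\,7\cdot8\cdot60\}$. If $N=2$, they give $|G|\le2\cdot6^3\cdot24=10\,368$.

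So assume that all these orbits have even length at least $4$. Then each type in the basket occurs an even number of times, and at least four times. As $(-K_X)^3>0$, the relations \eqref{eq:RR} leave only the baskets
$$
\{8\times(1,2),\ 4\times(1,3)\}\qquad\text{and}\qquad\{14\times(1,2)\}.
$$
Riemann--Roch gives $\dim R_2=2$ and $4$, respectively. Let $\Phi\in R_4$ be as in Lemma~\ref{l:square}, and let $f$ be its local equation.

For the first basket there is an orbit of four points of type $\frac13(1,1,2)$, and we need $|H|\le2592$. Let $Z$ be as in Lemma~\ref{l:GL3}(i). The centre of $\GL_2\times\GL_1$ is the torus $\{\mathrm{diag}(\lambda,\lambda,\lambda')\}/\mu_3$. If $Z\supset\mu_n^2$ with $n\ge5$, then $H$ contains the reflection $z\mapsto\zeta_nz$. This forces $z^4\mid f$, which is impossible. Now $|H|>2592$ would imply $|Z|>43$, so $L=\Q(\zeta_e)$ with $e\in\{8,10,12\}$. In these cases $|Z|$ is at most $32$, $20$, $72$, and $c$ is $24$, $60$, $24$. This is a contradiction.

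For the second basket some orbit contributes $6$, $10$ or $14$ points to the basket. It consists of $N\in\{6,10,14\}$ points of type $\frac12(1,1,1)$. If $N<14$, there is another orbit of length $4$ or $8$. A $p$-subgroup of $G$ with $p$ odd fixes one of its points, and so embeds in $\GL_3(L')\times\GL_1(L')$ with $[L':\Q]$ dividing $8$. Therefore, if $N<14$, then $G$ has no elements of order $11$, and abelian $3$-subgroups and $7$-subgroups of $H$ have order at most $27$ and $7$. Indeed, a weight of order $7$ or $9$ has three conjugates over $L'$.

By \eqref{eq:wt} for a lowest monomial of $f$, the number of scalars in $H\subset\GL(U)$ divides $4-j$, where $-2\le j\le3$. So it is at most $6$, and if it equals $6$, then $(\det U)^2=1$.

We apply Lemma~\ref{l:GL3}. If $e=2$, then $|H|\le720$, which suffices. If $e>2$, then $L$ is totally imaginary, and it has only one quadratic subfield, as $4\nmid m$. In particular, $\sqrt5\notin L$.

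Let $N=6$. We check that $|H|\le1296$. This is clear in case~(iii), and also if $e\le6$, since $c\le36$. Let $e$ be $14$ or $18$. In case~(ii) we have $|A|\le8\cdot27$. In case~(i) with $e=14$ we have $|H|\le28\cdot28$. In case~(i) with $e=18$ the Sylow $3$-subgroup is abelian, so $|H|\le32\cdot27$.

Let $N$ be $10$ or $14$. As there are no elements of order $11$ for $N=10$, the estimates of Lemma~\ref{l:GL3} hold with $e\le6$ and $c\le24$. If $|H|>740$, then $Z=\mu_6^2$, or $A=\mu_6^3$, or $H$ is an extension of the full Hessian group by $\mu_6$. In each case $H$ contains six scalars and an element conjugate to $\mathrm{diag}(1,1,\zeta_3)$. This contradicts $(\det U)^2=1$. So $|G|\le14\cdot740=10\,360$.
\end{proof}

Now let $h>0$. We follow Alexeev~\cite{Ale}. The log discrepancies of the pair $(X,|V|)$ are positive integers. So $|V|$ has no fixed components, the pair is canonical, and a general member $\overline S\in|V|$ is a K3 surface with Du Val singularities. Let $\pi\colon Y\to X_\C$ be a $\Q$-factorial terminal modification of this pair. By \cite{Ale}, \S\,1, the threefold $Y$ is Gorenstein, and the transform of $|V|$ is the complete system $|M|$, where $M=-K_Y$. This system has at most isolated base points, and its general member $S$ is a smooth K3 surface. Since a complete system without fixed curves on a K3 surface is free~\cite{SD}, the system $|M|$ is free. Let $\psi$ be the map it defines.

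\begin{lemma}\label{l:small}
If $h>0$ and $\dim\psi(Y)<3$, then $|G|\le10\,368$.
\end{lemma}

\begin{proof}
We use Nikulin's list~\cite{Nik}. An abelian symplectic group on a K3 surface has order at most $12$, or it is $(\Z/2\Z)^4$ or $(\Z/4\Z)^2$.

Suppose that $\psi(Y)$ is a surface. The Stein factorization of $\psi$ is a genus one fibration over a real geometrically rational surface, on which $G$ acts through a group of order at most $432$. The translations form a subgroup $T$ of index at most $2$ in the kernel. The group $T$ acts symplectically on $S$ and has at most two generators. By the Weil pairing it is not $(\Z/4\Z)^2$. So $|G|\le432\cdot2\cdot12=10\,368$.

Suppose that $\psi(Y)$ is a curve. Then $h=2$, since $S$ is irreducible. The kernel $K$ of the action on $V$ has index at most $12$. It acts faithfully and symplectically on the minimal resolution of a general member of $|V|$ through a real point. The real locus of this K3 surface is oriented by the $2$-form, and its total Betti number is at most $24$ by the Smith inequality. Take a $K$-orbit of its components, consisting of $n$ surfaces of genus $\gamma$. Then $n(\gamma+1)\le12$. The stabilizer of a component acts on it faithfully and preserves orientation. So its order is at most $60$ for $\gamma=0$, at most $6\cdot16$ for $\gamma=1$, and at most $84(\gamma-1)$ otherwise. Hence $|K|\le840$ and $|G|\le10\,080$.
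\end{proof}

From now on $\dim\psi(Y)=3$. Let $\overline X$ be the normalization of $\psi(Y)$ in the function field of $X$. It is defined over $\Q$ and carries an action of $G$. A \emph{plane} is a surface in $\overline X$ of degree $1$; it is isomorphic to $\PP^2$.

\begin{lemma}\label{l:planes}
There is a plane $\Pi\subset\overline X$ with $N\le15$. On some $H$-equivariant model it is the exceptional divisor over a germ $(\C^3,0)/\{\pm1\}$. Here $U=V|_\Pi$ is defined over $L$, and sections in $V$ are given by regular odd functions.
\end{lemma}

\begin{proof}
Write $-\pi^*K_X=M+\sum a_iE_i$ with $a_i>0$, and restrict to $S$. We get a nef divisor $D=M|_S+B$ with $B\ge0$. Since $M^3=2h-6$ and $b(r-b)/r\le\frac13(r-\frac1r)$, the relations \eqref{eq:RR} give
$$
0<D^2-M^3<8 .
$$
By the Hodge index theorem $M\cdot B>0$. As $D\cdot B\ge0$, we also have $M\cdot B<8$.

Take $E_i$ with $M^2\cdot E_i>0$, and consider the irreducible curve $C=E_i\cap S$. If $\pi$ does not contract $C$, then $a_i\ge1$. So in any case $H^0(S,M+C)$ embeds in $H^0(\overline S,-K_X|_{\overline S})$, whose dimension is $h-1=h^0(S,M)$. By Riemann--Roch on $S$ this forces $M\cdot C=1$. Thus $E_i$ maps to a plane and $C^2=-2$. If $C$ is contracted, then $D\cdot C=0$ gives $a_i\ge\frac12$. Hence the number of planes which are exceptional over $X$ lies between $1$ and $15$. This set of planes is $\Gamma$-invariant. Let $\Pi$ be one of them.

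After flops over $\overline X$, the transform $\Pi'\subset Y$ of $\Pi$ is nef over $\overline X$. It is a Cartier divisor, as $Y$ is terminal, Gorenstein and $\Q$-factorial. So $\omega_{\Pi'}$ is nef over $\Pi$. On a resolution of $\Pi'$, the difference of the pullbacks of $\omega_{\Pi'}$ and $\omega_\Pi$ is exceptional and nef over $\Pi$. On the minimal resolution of the normalization it is also effective and contains every exceptional curve. By negativity it is zero, so $\Pi'\simeq\Pi$. Thus $Y$ is smooth along $\Pi'$, with normal bundle $\OO(-2)$. Near $\Pi'$ the threefold $Y$ coincides with $\operatorname{Proj}\bigoplus_{j\ge0}\OO_{\overline X}(j\Pi)$, on which $H$ acts. Contracting $\Pi'$ analytically gives the required germ.
\end{proof}

\begin{lemma}\label{l:average}
Let $\Pi$ be as in Lemma~\ref{l:planes}, with $m=N$. Let $A\subset H$ be a diagonal subgroup which is normal in $G$. If $\chi_1$ has order $n$ with $\varphi(n)\ge8$, then $|A|\le3n$.
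\end{lemma}

\begin{proof}
For a weight $\chi$ of $V$, let $j(\chi)$ be the least order of vanishing along $\Pi$ of a section of $M$ of weight $\chi$. Then $\chi$ is the weight of a monomial of degree $1+2j(\chi)$. Let $O$ be the $\Gamma$-orbit of $\chi_1$. The products $\prod_{\chi\in O}s_\chi$, with $s_\chi$ of weight $\chi$, span an invariant subspace of $R_{|O|}$ defined over $\Q$. By Definition~\ref{d1} the mean value of $j$ on $O$ is less than~$1$. Since $m=N$, the stabilizer of $\Pi$ in $\Gamma$ permutes the Galois orbits in $O$ transitively, and it preserves $j$. So the mean value on the Galois orbit of $\chi_1$ is less than $1$ too.

Let $k\le3$ be the number of conjugates of $\chi_1$ with $j=0$. At most $k-1$ conjugates have $j\ge2$, so at least $9-2k$ have $j=1$. All conjugates vanish on $A_1=\ker\chi_1$. If $k=3$, then $A_1$ is trivial. If $k=2$, say $\chi_2$ vanishes on $A_1$. Among five cubic monomials one has $a_3\ne1$, so $|A_1|\le2$ by \eqref{eq:wt}. If $k=1$, then among seven cubic monomials two have independent vectors $(a_2-1,a_3-1)$. Their determinant is at most $3$ in absolute value, so $|A_1|\le3$.
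\end{proof}

\begin{proposition}\label{p:nongor}
If $X$ is exceptional and not Gorenstein, then $|G|\le10\,368$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{l:h0} and~\ref{l:small} we may take $\Pi$ as in Lemma~\ref{l:planes}. If $m$ is odd, then $|G|\le15\cdot248$. Let $m$ be even, so that $N\le14$. It suffices to show that $|H|\le740$, or that $|H|\le864$ if $m=6$. Note that $m\ge8$ implies $m=N$.

Let $f$ be the local equation of the section $\Phi\in R_2$ from Lemma~\ref{l:square}. It is a sum of squares of odd functions, so its multiplicity is $2$ or $4$. By \eqref{eq:wt} a lowest monomial gives a relation between the weights of any diagonal subgroup. Up to order, its coefficients are
\begin{equation}\label{eq:rel}
(2,0,0),\ (1,1,0),\ (3,-1,-1),\ (2,0,-1),\ (1,1,-1)\ \text{ or }\ (1,0,0).
\end{equation}
In particular, $H$ contains at most two scalars.

\emph{Case 1: $U$ is irreducible over $\C$.} If $H$ is primitive, then $|H|\le720$. Otherwise its diagonal subgroup satisfies all cyclic shifts of a relation \eqref{eq:rel}. The circulant determinants are $8,2,16,7,4,1$, so $|H|\le96$.

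\emph{Case 2: $U=U_2\oplus U_1$ with $U_2$ irreducible.} Let $Z$ be as in Lemma~\ref{l:GL3}(i). It lies in the torus $\{\mathrm{diag}(\lambda,\lambda,\lambda')\}/\{\pm1\}$, whose characters are the pairs $(p,q)$ with $p+q$ even. For every monomial of $f$ the character $(p,q)=(a_1+a_2-4,\,a_3-2)$ vanishes on $Z$.

Suppose that no monomial has both $p<0$ and $q<0$. The klt condition then gives two monomials with $p<0\le q$, $q'<0\le p'$ and $0<pq'-p'q\le8$. Hence $|Z|\le4$ and $|H|\le4c\le720$.

Otherwise some monomial has $(a_1+a_2,a_3)$ equal to $(1,1)$, $(3,1)$ or $(2,0)$. The first value contradicts the irreducibility of $U_2$. For the second, $H/Z$ preserves a binary cubic and $Z$ acts trivially on $U_2$, so $|H|\le6e\le252$. For the third, $U_2$ has an invariant nondegenerate quadratic form. Then $A=\ker(\det U_2)$ has index $2$ and weights $\chi_1,-\chi_1,\chi_3$. Let $n$ and $n'$ be the orders of $\chi_1$ and $\chi_3$. We have $|H|\le2nn'$, and $L$ contains $\zeta_n+\zeta_n^{-1}$ and $\zeta_{n'}$. If $n'\le2$, then $|H|\le360$. If $n'>2$, then $L$ is totally imaginary, so $\varphi(n)$ and $\varphi(n')$ are at most $m$. If both are at most $6$, then $|H|\le2\cdot18^2=648$. If not, then $m=N$. In this case each element of $G$ takes $\Pi$ to a Galois conjugate, so $H$ and $A$ are normal in $G$. Lemma~\ref{l:average} gives $|H|\le6\cdot42$.

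\emph{Case 3: $H$ is abelian.} By \eqref{eq:rel}, two of the $\chi_i$ generate a subgroup of index at most $2$ in $\widehat H$. So $|H|\le648$ unless some weight, say $\chi_1$, has order $n$ with $\varphi(n)\ge8$. If $m\ge8$, then $H$ is normal and $|H|\le3n\le450$ by Lemma~\ref{l:average}. If $m\le6$, then $\chi_1$ is conjugate over $L$ to another $\chi_i$. If all three are conjugate, then $|H|\le60$. Otherwise $\varphi(n)\le2m$ and $|H|\le ne$. This is at most $360$ for $m=4$, and at most $42\cdot18=756$ for $m=6$.
\end{proof}

\section{Singular threefolds of large genus}\label{s6}

From now on $X$ is Gorenstein. Its genus is $g=h-2$. We need the following facts.

\begin{theorem}[{\cite{P2}, Theorems 1.1 and 2.2}]\label{t:planes}
Suppose that $\mathrm{Pic}(X_\C)=\Z K_X$. Then $g\le10$ or $g=12$, and $|V|$ is free. It is very ample if $g\ge4$. The image is an intersection of quadrics if $g\ge5$, and it contains no planes if $g\ge6$.
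\end{theorem}

\begin{remark}
The results of \cite{P1} and \cite{P2} are stated for a finite group of automorphisms or for a Galois group. The proofs of those we use need only a group acting on the scheme $X_{\overline\Q}$ with invariant class group of rank one. So they apply to $\Gamma$.
\end{remark}

In the rest of this section $\mathrm{Pic}(X_\C)=\Z K_X$, $g\ge6$, the group $\Aut(X_\C)$ is finite, and $P$ is a singular point with Milnor number $\mu$. Put $\delta=18-g+h^{1,2}$, where the Hodge number is that of a smooth threefold of the same genus~\cite{IP}. Table~\ref{tab2} gives $\delta$ and defines a number $\beta$. Note that $2\beta\delta\le10\,368$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$h=g+2$ & 8&9&10&11&12&14\\ \hline
$\delta$ & 22&18&15&12&10&6\\ \hline
$\lfloor10\,368/\delta\rfloor$ & 471&576&691&864&1036&1728\\ \hline
$\beta$ & 144&288&288&432&432&720\\ \hline
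\end{tabular}
\medskip
\caption{Numerical data for $g\ge6$.}\label{tab2}
\end{table}

The next lemma is a variant of Namikawa's bound on the number of singular points~\cite{Nam}.

\begin{lemma}\label{l:milnor}
We have $N\lceil\mu/2\rceil\le\delta$.
\end{lemma}

\begin{proof}
By \cite{Nam}, the deformations of $X$ are unobstructed and $X$ has a smoothing $X_t$. Neither $X$ nor a general $X_t$ has nonzero vector fields. So for the smooth locus $X^0$ we get
$$
h^1(X^0,T_{X^0})=\dim\mathrm{Ext}^1(\Omega^1_X,\OO_X)=-\chi(T_{X_t})=\delta .
$$
Let $\nu\colon\widetilde X\to X$ be a log resolution of the singular points, with reduced exceptional divisor $E$. The sheaf $\mathcal F=\Omega^2(\log E)(-E)\otimes\nu^*\OO(-K_X)$ restricts to $T_{X^0}$, and $H^2(\mathcal F)=0$ by Steenbrink's vanishing theorem~\cite{St1}. So $H^1(X^0,T_{X^0})$ surjects onto $H^2_E(\mathcal F)$, which is dual to $R^1\nu_*\Omega^1(\log E)$. In terms of the Du Bois and link invariants, the stalk of the last sheaf at $P$ has dimension $b^{1,1}+\ell^{1,1}$. On the other hand, $\mu=2b^{1,1}+\ell^{1,1}$ by \cite{St2}, Theorem~6.
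\end{proof}

Choose analytic coordinates $x,y,z,u$ at $P$ in which $H$ acts linearly and the equation of $X$ is semi-invariant. Let $T$ be their span. Filter $V\otimes\C$ by the order of vanishing at $P$. The first three quotients are a character $\chi$, the representation $U=\chi\otimes T$, and a space $Q$ of quadrics on the projectivized tangent cone. As $X$ is cut out by quadrics, the base points of $Q$ correspond to lines on $X$ through $P$. Since $X$ contains no planes,
\begin{equation}\label{eq:Q}
\text{the base locus of $Q$ contains no line.}
\end{equation}
The character $\chi$ is the character of the equation divided by $\det T$. For a diagonal subgroup $A\subset H$ we denote by $w_1,\dots,w_4$ the weights of $U$ corresponding to $x,y,z,u$. If the equation contains $xy$, then $\chi=w_3+w_4$, and $z$, $u$ have weights $-w_4$, $-w_3$. Finally, let $f$ be the local equation of the section $\Phi\in R_2$ from Lemma~\ref{l:square}.

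\begin{lemma}\label{l:two}
Let $A\subset G$ be abelian. If two weights of $V$ generate a subgroup of index at most $2$ in $\widehat A$, then $|A|\le\beta$.
\end{lemma}

\begin{proof}
Let $n$ and $n'$ be the orders of the two weights. If they are conjugate, then $|A|\le84$. Otherwise $\varphi(n)+\varphi(n')\le h$, which gives $nn'\le\beta$. If the index is $2$, then $V$ has a weight outside the subgroup. Then $\varphi(n)+\varphi(n')\le h-1$, which gives $nn'\le\beta/2$.
\end{proof}

\begin{lemma}\label{l:node}
If $P$ is a node, then $|H|\le10\,368/\delta$.
\end{lemma}

\begin{proof}
Take the equation $xy=zu$, so that $w_1+w_2=w_3+w_4=\chi$. The blowup of $P$ has log discrepancy $2$. Hence $f$ contains a monomial of degree $k\le3$, and on any diagonal subgroup
\begin{equation}\label{eq:node}
(2-k)\chi+w_{i_1}+\dots+w_{i_k}=0 .
\end{equation}
In particular, the number $s$ of elements of $H$ acting on $T$ by scalars is at most $4$. The subgroup of $H$ preserving both rulings of the exceptional quadric has index at most $2$. Its quotient by the scalars is a subgroup of $H_1\times H_2\subset\PGL_2(\C)^2$ which maps onto both factors.

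\emph{Case 1: neither $H_1$ nor $H_2$ is polyhedral.} In suitable coordinates $H$ is monomial. Its diagonal subgroup $A$ satisfies $H/A\subset\mathfrak D_4$, the dihedral group of order $8$. The group $\widehat A$ is generated by $\chi$, one of $w_1,w_2$, and one of $w_3,w_4$. For a suitable choice of these generators, \eqref{eq:node} has a coefficient $\pm1$ or $\pm2$. So $|A|\le\beta$ by Lemma~\ref{l:two}, and we are done if $[H:A]\le2$.

Let $[H:A]\ge4$. Then $H/A$ contains the central element $w_i\mapsto\chi-w_i$. If $[H:A]=8$, then $H$ permutes the $w_i$ transitively. Let $n$ and $n'$ be the orders of $w_1$ and $w_3$. Adding \eqref{eq:node} to its image under the central element gives $(4-k)\chi=0$.

If $k=1$, we may assume that $w_1=-\chi$ has order dividing $3$. Then $|H|\le\max\{72,12n'\}$, which is at most $360$ for $h\le11$ and at most $504$ in general. For the other values of $k$ we get $2\chi=0$.

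Suppose that $\chi\notin\langle w_1,w_3\rangle$. If $w_1$ and $w_3$ are conjugate, then $2\varphi(n)<h$ and $|A|\le36$. If not, then counting the conjugates of all four $w_i$ gives $2\varphi(n)+2\varphi(n')<h$. So $|A|\le2nn'$ is at most $24$ for $h=8$, at most $72$ for $h\le12$, and at most $144$ for $h=14$. In all these cases $8|A|\le10\,368/\delta$.

Suppose that $\widehat A=\langle w_1,w_3\rangle$. If $w_1$ and $w_3$ are conjugate, then $|H|\le8\cdot42$. If not, then $\varphi(n)+\varphi(n')<h$, so $|A|\le\beta/2$. This settles the case $[H:A]=4$. For $[H:A]=8$ we have $n=n'$. The required inequality can then fail only if $A\simeq(\Z/n\Z)^2$, with $n\in\{10,12\}$ and $h\le12$, or with $n=18$ and $h=14$. If $\chi\ne0$, then by symmetry $\chi$ lies in neither $\langle w_1\rangle$ nor $\langle w_3\rangle$. So $w_1,w_2,w_3$ are pairwise non-conjugate and $3\varphi(n)<h$, which is false. If $\chi=0$, then by \eqref{eq:Q} the space $Q$ has a nonzero weight. By symmetry it has the four weights $\pm2w_1,\pm2w_3$, or the four weights $\pm w_1\pm w_3$. None of them is conjugate to $w_1$ or $w_3$, so $h\ge2\varphi(n)+5$. This is also false.

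\emph{Case 2: $H_1$ is polyhedral.} Let $K_i\subset H_i$ be the subgroup acting trivially on the other factor, so that $H_1/K_1\simeq H_2/K_2$. The space $Q$ lies in the tensor product of the two adjoint representations. A scalar $\lambda$ acts on $\chi$, $U$, $Q$ by $\lambda^{-2}$, $\lambda^{-1}$, $1$. So if $s=4$, then $h\ge9+\dim Q$.

If $K_1$ is trivial, then $|H|\le120s$, which suffices. Otherwise $K_1$ contains the Klein four-group. Then $s$ is $2$ or $4$, and $\dim Q$ is divisible by $3$.

Suppose that $K_2$ has exponent at most $2$. If $H_1\ne\Al_5$, then $|H|\le192s$, and $h\ge12$ when $s=4$. If $H_1=\Al_5$, then $Q$ and its conjugates have total dimension at least $6$. So $h\ge11$, $s=2$ and $|H|\le480$.

Suppose that $K_2$ is cyclic or dihedral and contains a rotation of order $n\ge3$. By \eqref{eq:Q} both $\zeta_n$ and $\zeta_n^{-1}$ are its eigenvalues on $Q$, each with multiplicity $3$. So $h\ge5+3\varphi(n)$ and $s=2$. Also $H_1\ne\Al_5$, since otherwise $h\ge5+12$. Hence $h\ge11$, $n\le6$, and $|H|\le2\cdot24\cdot12$.

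Finally, if $K_2$ is polyhedral, then so is $K_1$, and $\dim Q=9$. Then $h=14$ and $U$ is the $(-1)$-eigenspace of a central involution. So $H\subset\GL_4(\Q)$ and $|H|\le1152$.
\end{proof}

\begin{proposition}\label{p:sing}
Under the assumptions of this section, $|G|\le10\,368$.
\end{proposition}

\begin{proof}
If $N=1$, then $G\subset\GL_4(\Q)$. Let $N\ge2$. Nodes are covered by Lemmas~\ref{l:milnor} and~\ref{l:node}. For the other compound Du Val points we split off the quadratic part of the equation equivariantly and distinguish cases by its rank.

\emph{Rank $3$.} The equation is $xy+z^2+u^k$. The group $H$ acts on $\langle x,y,z\rangle$ by $\lambda\rho$ with $\rho\in\SO_3(\C)$, and on $u$ by a character $\tau$ with $\lambda^2=\tau^k$. If $\rho(H)$ is cyclic or dihedral, then $H$ has a diagonal subgroup of index at most $2$ on which $2w_4=kw_3$. So $|H|\le2\beta$ by Lemma~\ref{l:two}.

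If $\rho(H)$ is polyhedral, let $n$ be the order of $\tau$ on $\ker\rho$. Then $|H|\le2n|\rho(H)|$. The space $V$ contains $\chi$ and the irreducible representation $\tau^{-1}\rho$. For $h\le12$ the latter has at most three conjugates. So $n\le6$, and $n\le2$ if $\rho(H)=\Al_5$. Thus $|H|\le288$. For $h=14$ we get $n\le12$ and $|H|\le1440$.

\emph{Rank $2$.} The equation is $xy+F(z,u)$, where $F$ has multiplicity $a\ge3$. We have $\mu\ge(a-1)^2$, so $N\le\delta/2$.

Suppose that the image of $H$ in $\PGL(\langle z,u\rangle)$ is cyclic or dihedral. Then $H$ has a diagonal subgroup $A$ of index at most $4$, and $\widehat A=\langle w_1,w_3,w_4\rangle$. We may assume that no monomial of $f$ is divisible by $xy$. The valuation with weights $(\frac a2,\frac a2,1,1)$ has log discrepancy $2$. So, up to exchanging $x$ and $y$, the function $f$ contains a monomial $x^iz^ju^l$ with $ia/2+j+l<4$. If $i>0$, then $i\le2$ and $iw_1\in\langle w_3,w_4\rangle$. If $i=0$, then $(2-l)w_3+(2-j)w_4=0$ and $\min\{j,l\}\le1$. In both cases Lemma~\ref{l:two} applies, and $|G|\le4\beta N\le2\beta\delta$.

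Suppose that the image is polyhedral. Then $a\ge4$, while Lemma~\ref{l:milnor} gives $a\le5$. So the image is $\Al_4$ and $N\le\delta/5$. In particular, $h\le12$. A diagonal subgroup $A$ of index at most $24$ has $w_3=w_4$ and $\widehat A=\langle w_1,w_3\rangle$. Either $A$ is cyclic of order at most $42$, or the orders $n,n'$ of $w_1,w_3$ satisfy $\varphi(n)+2\varphi(n')\le h$. For $h=8$, $h\le10$ and $h\le12$ this bounds $N|A|$ by $4\cdot72$, $3\cdot108$ and $2\cdot180$. So $|G|\le24\cdot360$.

\emph{Rank $1$.} The equation is $x^2+F(y,z,u)$, where $F$ has multiplicity $3$. So $\mu\ge8$ and $N\le\delta/4$. The representation $U_3=\chi\otimes\langle y,z,u\rangle$ is defined over $L$. It is faithful: an element of its kernel acts on $x$ by $\xi$ and on $y,z,u$ by $\lambda$, where $\xi^2=\lambda^3$ and $\xi=\lambda$. By Lemma~\ref{l:GL3} we are done unless $m=N=4$. In this case $h\le9$, and we need $|H|\le2592$.

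If $U_3$ is irreducible, then it has at most two conjugates. Its Schur index divides both $3$ and $4$, so it is defined over a field of degree at most $2$. Hence $|H|\le2160$. If $H$ is abelian, counting weights gives $|H|\le12\cdot6\cdot6$. Otherwise $U_3=U_2\oplus U_1$ with $U_2$ irreducible. If $U_2$ has four conjugates, then $U_1$ is rational and $|H|\le2\cdot12\cdot60$. If it has at most two, then the image of $H$ in $\GL(U_2)$ has order at most $144$, so $|H|\le12\cdot144$.
\end{proof}

\section{The remaining Gorenstein threefolds}\label{s7}

\begin{lemma}\label{l:inf}
If $-K_X$ is divisible in $\mathrm{Pic}(X_\C)$, or if $\Aut(X_\C)$ is infinite, then $|G|\le5184$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:conj} the class $-K_X$ is not divisible by $2$. If it is divisible by $3$, then $X_\C$ is a quadric. So it suffices to treat the case of a nontrivial identity component $\Aut^0(X)$, which is a linear algebraic group.

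If its general orbit has dimension $1$ or $2$, then Corollary~\ref{c:fib} applies. Suppose that there is an open orbit with nonempty complement. On an equivariant resolution all vector fields are tangent to some boundary divisor. So the image of $\Lambda^3H^0(X,T_X)$ in $V$ violates Definition~\ref{d1}. Thus $X_\C$ is homogeneous. The only homogeneous threefold of odd index with invariant Picard rank one is the quadric. For it $G$ embeds in $\GL_5(\Q)$, and \eqref{eq:GL} applies.
\end{proof}

In the next two lemmas $\Aut(X_\C)$ is finite and $-K_X$ is not divisible.

\begin{lemma}\label{l:prime}
If $X_\C$ has Picard rank $1$, then $|G|\le10\,368$.
\end{lemma}

\begin{proof}
If $g\le3$, then $|V|$ defines a map of degree at most $2$ onto its image. So $|G|\le3840$ by \eqref{eq:GL}. If $g\ge4$, then $G$ embeds in $\GL(V)$ and does not contain $-1$. Fix an invariant positive definite form, and use it to view the quadrics containing $X$ as symmetric operators.

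If $g=4$, then $X$ lies on a unique quadric. Its operator $\theta$ is not scalar, because $X$ has real points. Elements of $G$ take $\theta$ to $\pm\theta$. The centralizer of $\theta$ is a product of groups $\GL_{n_i}(F_i)$ with totally real $F_i$, where $\sum n_i[F_i:\Q]=6$ and all $n_i<6$. By \eqref{eq:GL} and \S\,\ref{s2} its finite subgroups have order at most $1152\cdot12$. If $\theta$ is conjugate to $-\theta$, they have order at most $1152\cdot4$. As $-1\notin G$, we get $|G|\le6912$.

If $g=5$, then $G$ acts on the three-dimensional space of quadrics through a group of order at most $48$. The kernel lies in the group of orthogonal matrices commuting with the three operators. This is a product of compact orthogonal, unitary and symplectic groups. It preserves $X$, so it is finite, and hence it is $\{\pm1\}^k$ with $k\le7$. Thus $|G|\le48\cdot64$.

Let $g\ge6$. By Proposition~\ref{p:sing} we may assume that $X$ is smooth. For $g=6$ the Pl\"ucker quadrics form a canonical five-dimensional space, and the kernel of the action on its projectivization has order at most $2$ (see~\cite{DK}). So $|G|\le3840$.

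For $g\ge7$ we use \cite{KPS}, Theorem~1.1.1 and \S\,4.3. For $g=7$ the group $G$ acts faithfully on a curve of genus $7$, so $|G|\le504$. For $g=8$ it acts faithfully on a smooth cubic threefold, so $|G|\le9720$ by~\cite{WY}. In the remaining cases it acts faithfully on the Hilbert scheme of conics $S$, which is a smooth surface over $\Q$. For $g=9$ this surface is ruled over a curve of genus $3$, so $|G|\le24\cdot168$. For $g=12$ it is a form of $\PP^2$, and Lemma~\ref{l:surf} applies.

For $g=10$ the surface $S$ is geometrically abelian. The group $G$ acts on $H^0(S,\Omega^1_S)$ through a group of order at most $12$, and the kernel $K$ consists of translations. So $K$ acts freely on the universal conic. Nine conics pass through a general point of $X$ (see~\cite{Tak}). Thus the pullback of $-K_X$ to the universal conic has degree $9\cdot18=162$. This line bundle descends to the quotient by $K$, so $|K|$ divides $162$, and $|G|\le1944$.
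\end{proof}

\begin{lemma}\label{l:rank}
If $X_\C$ has Picard rank $\rho>1$, then $|G|\le10\,368$.
\end{lemma}

\begin{proof}
By \cite{P1}, Theorem~1.2 and \S\,6, the threefold $X_\C$ has the same Picard lattice and nef cone as its smoothing. The pair $(\rho,(-K_X)^3)$ is one of
$$
(2,28),\quad(3,30),\quad(3,12),\quad(4,24),\quad(2,12),\quad(2,20).
$$

In the first two cases $-K_X$ is the sum of the classes $E_i$ of the exceptional divisors of the extremal contractions of the smoothing. These classes are effective on $X_\C$ by semicontinuity. Each satisfies $B_i^2\cdot E_i=0$ for some nef and big class $B_i$, so it contains a single divisor. The sum of these divisors gives an invariant line in $V$, which is impossible.

In the other cases $-K_X=M_1+\dots+M_\rho$, where the $M_i$ generate the nef cone and are permuted transitively by $\Gamma$. By vanishing, $h^0(M_i)$ is the same as on the smoothing. The contraction defined by $M_i$ has a normal target of dimension $n$, with an ample divisor of degree $1$ having $n+1$ sections. So the target is $\PP^n$. We get a finite morphism to $(\PP^n)^\rho$, where $n=1,1,2,3$ in the four cases. If it is a double cover of its image, then the ramification divisor is anticanonical, which is impossible. This excludes $(3,12)$. In the three remaining cases $X_\C$ is the normalization of its image. Let $G_0\subset G$ be the subgroup fixing all $M_i$. By Lemma~\ref{l:conj}, complex conjugation fixes some $M_i$, and the corresponding factor is $\PP^n_\R$.

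In case $(4,24)$ the image is a divisor of multidegree $(1,1,1,1)$. On a real factor, and hence on every factor, $G_0$ acts through a cyclic or dihedral group. So a subgroup of index at most $16$ is diagonal. The diagonal group preserving the divisor is finite. Its order is the index of the lattice spanned by the differences of some vertices of the unit cube in $\R^4$, so it is at most $4!$. Thus $|G|\le24\cdot16\cdot24=9216$.

In case $(2,12)$ the image is a divisor of bidegree $(2,2)$, and $G_0\subset\SO(3)\times\SO(3)$. If $G_0$ contained a rotation of order at least $5$ of one factor alone, then the equation would be semi-invariant under a one-dimensional torus. So the kernel of a projection has order at most $24$. Elements of finite order in $\GL_9(\Q)$ have order at most $60$, so the image of the projection has order at most $120$. Thus $|G|\le5760$.

In case $(2,20)$ the image is the graph of a birational map of $\PP^3$ given by cubics. The group $G_0$ embeds in $\PGL_4(\R)$. So a subgroup $G_1\subset G$ of index at most $4$ lies in $\SO(4)/\{\pm1\}=\SO(3)\times\SO(3)$. A rotation of order $k$ in one factor acts on $\PP^3$ as $\mathrm{diag}(1,1,\zeta_k,\zeta_k)$. If $G_1$ contained such an element with $k\ge4$, then a one-dimensional torus would preserve the system of cubics. Hence the kernel of each projection of $G_1$ is $\Al_4$ or has order at most $6$. If both images have order at most $60$, then $|G_1|\le720$. Otherwise both images are cyclic or dihedral. Elements of finite order in $\GL_{13}(\Q)$ have order at most $210$, so $|G_1|\le6\cdot420$. Thus $|G|\le10\,080$.
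\end{proof}

\section{Proof of the main results}\label{s8}

\begin{proof}[Proof of Theorem~\ref{t3}]
Regularize the action of $G$, resolve the singularities equivariantly, and run a $G$-minimal model program over $\Q$ (see~\cite{P3}). Being real is a birational property, so we obtain a real $G$-Mori fibre space. If its base has positive dimension, apply Corollary~\ref{c:fib}. Otherwise we have a Fano threefold as in \S\,\ref{s4}. If it is not exceptional, apply Proposition~\ref{p:nonexc}. If it is exceptional and not Gorenstein, apply Proposition~\ref{p:nongor}. The exceptional Gorenstein case is covered by Lemmas~\ref{l:inf}, \ref{l:prime} and~\ref{l:rank}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
The upper bound is Theorem~\ref{t3} for $X=\PP^3$. It is attained by the group~\eqref{eq:ex}.
\end{proof}

\end{document}
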